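\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{Lagrangian shadows and Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The shadows of Lagrangian cobordisms define a metric that lies between the spectral metric and Hofer's metric. We prove that it is equivalent to neither. On the Hamiltonian orbit of any essential separating curve in a closed surface, every ball of the shadow metric has infinite Hofer diameter. On the space of equators of the two-sphere we compute the shadow metric in dynamical terms. We deduce that this metric, and the fragmentation pseudo-metric attached to any finite family of equators, has infinite diameter. This strengthens the recent solution of the equator problem by Polterovich and Shelukhin.
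\end{abstract}

\maketitle

\section{Introduction and main results}

Let $L$ and $L'$ be Hamiltonian isotopic Lagrangian submanifolds of a closed symplectic manifold $(M,\omega)$, either weakly exact or monotone. There are three standard ways to measure the energy separating them. Hofer's distance $d_H(L,L')$ \cite{Che} is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians whose time-one map takes $L$ to $L'$. The shadow distance $d(L,L')$ of Cornea and Shelukhin \cite{CS} allows Lagrangian cobordisms in place of isotopies. The spectral distance $\gamma(L,L')$, defined when Floer homology does not vanish, is read off from the filtered Floer complex. One has $\gamma\le d\le d_H$, see \cite{CS,Bis}. Biran, Cornea and Shelukhin \cite{BCS} extended $d$ to cobordisms with many ends, and bounded the resulting pseudo-metrics from below by algebraic weights on the Fukaya category.

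These inequalities leave open what the shadow actually measures. We consider three questions.

\begin{itemize}
\item[I.] Can a cobordism be substantially cheaper than every Hamiltonian isotopy with the same ends (see Theorem \ref{t:A})?
\item[II.] Can the minimal shadow be expressed without mentioning cobordisms (see Theorem \ref{t:B})?
\item[III.] Can the minimal shadow be large while the Floer-theoretic distance stays bounded (see Theorem \ref{t:C})?
\end{itemize}

We answer I and III affirmatively, and II for equators in the two-sphere.

\subsection{Cobordisms versus isotopies}

We use the definitions of \cite{BCS}. A cobordism $V:L\leadsto(L_1,\dots,L_n)$ is a properly embedded Lagrangian submanifold of $\R^2\times M$. Outside a compact set it consists of the product of $L$ with a horizontal ray going to the right, and of the products of the $L_i$ with disjoint horizontal rays going to the left. Its shadow $\mathcal S(V)$ is the area of its projection to $\R^2$, with the bounded complementary regions filled in. Given a family $\mathcal F$ of Lagrangians, put
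$$d^{\mathcal F}(L,L')=\inf\{\mathcal S(V)\mid V:L\leadsto(F_1,\dots,L',\dots,F_n),\ n\ge 0,\ F_i\in\mathcal F\},$$
and $d=d^{\emptyset}$. The cobordisms may be disconnected. They are weakly exact in Theorem \ref{t:A}, and monotone with minimal Maslov number at least $2$ in Theorems \ref{t:B} and \ref{t:C}. In both classes $d$ is non-degenerate \cite{CS}.

\begin{mainthm}\label{t:A}
Let $L$ be a non-contractible separating curve in a closed symplectic surface $\Sigma$. For every $\epsilon>0$ there are $\phi\in\Ham(\Sigma)$ and $c>0$ such that, for all $n\ge1$,
$$d(L,\phi^n(L))\le\epsilon\qquad\text{and}\qquad d_H(L,\phi^n(L))\ge cn.$$
\end{mainthm}

Thus every $d$-ball in the Hamiltonian orbit of $L$ has infinite Hofer diameter, and there are curves $L_n$ in this orbit with $d(L,L_n)\to0$ and $d_H(L,L_n)\to\infty$. The two metrics have different topologies and different bounded sets. As far as we know, no connected Hamiltonian isotopic Lagrangians with $d<d_H$ were previously known in either of the two classes. The proof is given in \S\ref{s:A}.

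\subsection{The shadow metric on equators}

From now on closed surfaces have total area $1$. For Hamiltonian isotopic curves $L,L'\subset\Sigma$ define
\begin{equation}\label{eq:e}
e(L,L')=\inf\int_0^1\!\!\int_\Sigma (G^+_t-G^-_t)\,\omega\,dt .
\end{equation}
The infimum runs over pairs of Hamiltonians $G^-\le 0\le G^+$ whose flows are homotopic with fixed endpoints in $\Ham(\Sigma)$ and whose common time-one map takes $L$ to $L'$. This is a Lagrangian version of a seminorm studied by McDuff \cite{McD}. Taking $G^+_t=H_t-\min H_t$ and $G^-_t=H_t-\max H_t$, smoothed in $t$, shows that $e\le d_H$.

An equator is an embedded circle that cuts $S^2$ into two disks of equal area. The equators are exactly the connected monotone Lagrangians in $S^2$.

\begin{mainthm}\label{t:B}
For any two equators $L,L'\subset S^2$ we have $d(L,L')=e(L,L')$.
\end{mainthm}

\begin{mainthm}\label{t:C}
Let $L\subset S^2$ be an equator. There are $\phi\in\Ham(S^2)$ and $c>0$ with the following property. For every finite family $\mathcal F$ of equators there is a constant $C$ such that
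$$d^{\mathcal F}(\phi^n(L),L)\ge cn-C\qquad\text{for all } n\ge 1.$$
In particular, the space of equators has infinite diameter for the shadow metric.
\end{mainthm}

The spectral metric on equators is bounded \cite{KS}. Hence equators at bounded spectral distance may require arbitrarily large shadows, even if extra ends from a finite family are allowed. This contrasts with the algebraic retract approximability of all equators by finite families \cite{ABC}.

Since $d\le d_H$, Theorem \ref{t:C} contains the statement that the space of equators has infinite Hofer diameter. That was a long-standing problem (see \cite{ST}), recently solved by Polterovich and Shelukhin \cite{PS}. Their result is not used below, and we claim no novelty for this consequence.

\subsection{Outline of the proofs}

The lower bounds in Theorems \ref{t:A} and \ref{t:C} come from a single estimate for $e$. We place a link with $k$ components in the complement of $L$ and pass to the symmetric product $\Sym^k\Sigma$. There we inflate the symplectic form along the diagonal, so that a Floer trajectory spends a fixed amount of energy at each intersection with it. Such an intersection changes a braid by one half twist. It follows that if $\phi$ fixes the link, then $e(L,\phi(L))$ controls the number of half twists needed to bring the mapping class of $\phi$ into the stabilizer of $L$. Quasimorphisms show that this number can grow linearly under iteration.

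For the upper bound in Theorem \ref{t:A} we take $\phi$ supported in a disk that does not fit on either side of $L$. In a cyclic cover there is enough room to move a lift of $L$ off this disk at small cost. The resulting isotopy projects to a family of immersed curves, and the energy coordinate of the cobordism separates their branches.

For Theorem \ref{t:B} we foliate $\R^2\times S^2$ by holomorphic spheres. For a suitable almost complex structure the cobordism is almost fibered over an arc, and a modification of the symplectic form makes the holonomy along this arc carry one end to the other. The regions below and above the arc produce $G^+$ and $G^-$.

\begin{rem}
Several ingredients have earlier sources.

a. The Floer theory of links that we use is due to Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMS}. It was applied to braids and Hofer's norm by Morabito \cite{Mo}, Morabito--Trifa \cite{MT} and Chen \cite{Chen}. Bounding a Lagrangian distance by a quasimorphism that vanishes on the stabilizer is Khanevsky's method \cite{Kh}.

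b. Separating sheets by winding around a handle is related to the embeddings of Guth and Polterovich \cite{Gu}.

c. Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} proved by neck stretching that monotone tori in the monotone $S^2\times S^2$ are fibered. We need a base of arbitrarily large area, and we give a different argument. The relation between volume and holonomy goes back to Polterovich \cite{Po} and McDuff \cite{McD}. The gluing in \S\ref{s:glue} is that of Lalonde and McDuff \cite{LM1}.
\end{rem}

\subsection{Structure of the paper}
Section \ref{s:alg} is group-theoretic. Section \ref{s:floer} contains the Floer theory and the estimate for $e$. The three theorems are proved in \S\ref{s:main}. The proof of Theorem \ref{t:B} is independent of \S\ref{s:alg} and \S\ref{s:floer}. Our sign convention is $\omega(X_H,\cdot)=-dH$, and the plane has coordinates $(s,h)$ and area form $ds\wedge dh$.

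\section{Half twists and stabilizers of curves}\label{s:alg}

\subsection{A length function}\label{s:nu}
Let $\Sigma$ be a closed oriented surface, $\bx\subset\Sigma$ a finite set and $L\subset\Sigma\setminus\bx$ a simple closed curve. Write $\Gamma$ for the mapping class group of $(\Sigma,\bx)$, and $\Gamma_L$ for the stabilizer of the isotopy class of $L$ in $\Sigma\setminus\bx$. By a half twist we mean a positive or negative half twist along an arc joining two points of $\bx$.

For $f\in\Gamma$, let $\nu(f)\in\mathbb N\cup\{\infty\}$ be the least $n$ such that $f=h_1\cdots h_nf'$, with $h_i$ half twists and $f'\in\Gamma_L$. The set of half twists is invariant under conjugation and inversion. Therefore, for $f',f''\in\Gamma_L$ and any half twist $h$,
\begin{equation}\label{eq:nu}
\nu(f'ff'')=\nu(f),\qquad \nu(hf)\le\nu(f)+1 .
\end{equation}

Recall that $q:\Gamma\to\R$ is a homogeneous quasimorphism if $q(f^n)=nq(f)$ for all $n\in\Z$ and the defect $D=\sup|q(ff')-q(f)-q(f')|$ is finite. Such a function is conjugation invariant.

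\begin{lem}\label{l:q}
Let $q$ be a homogeneous quasimorphism that vanishes on $\Gamma_L$. If $q(f)\ne0$, then $\nu(f^n)\ge cn$ for some $c>0$ and all $n\ge1$.
\end{lem}

\begin{proof}
All positive half twists are conjugate, so $|q|$ has the same value $C$ on all half twists. Hence $n|q(f)|\le(C+D)\,\nu(f^n)$.
\end{proof}

\subsection{Essential separating curves}

\begin{prop}\label{p:twist}
Suppose that $L$ cuts $\Sigma$ into two parts $\Sigma_\pm$ of positive genus, containing $k_\pm$ points of $\bx$. Let $Z\subset\Sigma$ be a disk, with $\partial Z\cap\bx=\emptyset$, that contains $j>\max\{k_+,k_-\}$ points of $\bx$. Then the Dehn twist $t_Z$ along $\partial Z$ satisfies $\nu(t_Z^n)\ge cn$ for some $c>0$.
\end{prop}

\begin{proof}
For $x\in I\subset\bx$, remove from $\Sigma$ small disks around the points of $I$. Let $C_x$ be the boundary circle around $x$ and $t_x$ the Dehn twist along it. For a diffeomorphism $f$ equal to the identity near $\bx$, let $\tw_{x,I}(f)$ be its fractional Dehn twist coefficient at $C_x$ in this bordered surface.

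We recall its description as a translation number \cite[\S4]{IK}. Isotopy classes of essential arcs starting at a base point of $C_x$ are ordered by the relation ``lies to the right of''. Pick such an arc $\alpha$ and define $m_i$ by $t_x^{m_i}\alpha\le f^i\alpha<t_x^{m_i+1}\alpha$. Then $\tw_{x,I}(f)=\lim m_i/i$, independently of $\alpha$. The function $\tw_{x,I}$ is a homogeneous quasimorphism. Composing with $t_x$ increases it by $1$, and composing with $t_{x'}$ for $x'\neq x$ does not change it.

Set
$$q=\sum_{J\subset\bx,\ |J|=j}\ \ \sum_{x\in J}\ q_{x,J},\qquad q_{x,J}=\sum_{I:\ x\in I\subset J}(-1)^{|I|-1}\tw_{x,I}.$$
Our assumptions force $j\ge2$, so the signs in each $q_{x,J}$ add up to zero. Hence $q$ is unaffected by the twists $t_x$ and descends to the pure mapping class group $\Gamma_0\subset\Gamma$. It is invariant under conjugation by $\Gamma$, since its definition is symmetric in the points of $\bx$. Choose representatives $\rho$ for the finitely many cosets of $\Gamma_0$. Then $f\rho\mapsto q(f)$, for $f\in\Gamma_0$, is a quasimorphism on $\Gamma$. Its homogenization extends $q$, and we denote it by the same letter.

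We claim that $q$ vanishes on $\Gamma_L$. Each element of $\Gamma_L$ has a power represented by a diffeomorphism $f$ that is the identity near $\bx$ and preserves $\Sigma_+$ and $\Sigma_-$. Fix $x\in J$, say with $x\in\Sigma_+$. Take for $\alpha$ an arc from $C_x$ to itself that runs over a handle of $\Sigma_+$. The arcs $f^i\alpha$ and $t_x^m\alpha$ all lie in the incompressible subsurface cut off by $L$, and their order can be determined there. So $\tw_{x,I}(f)$ depends only on $I\cap\Sigma_+$. As $j>k_+$, there is a point $x'\in J\cap\Sigma_-$. The terms of $q_{x,J}(f)$ indexed by $I\not\ni x'$ and by $I\cup\{x'\}$ cancel, which proves the claim.

Finally we evaluate $q(t_Z)$. If $I\cap Z=\{x\}$, then $\partial Z$ is parallel to $C_x$ and $\tw_{x,I}(t_Z)=1$. In all other cases some essential arc starting on $C_x$ misses $\partial Z$, and $\tw_{x,I}(t_Z)=0$. So $q_{x,J}(t_Z)=0$ for $x\notin Z$, while for $x\in Z$
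$$q_{x,J}(t_Z)=\sum_{I'\subset J\setminus Z}(-1)^{|I'|}.$$
This equals $1$ if $J=\bx\cap Z$ and $0$ otherwise. Thus $q(t_Z)=j$, and Lemma \ref{l:q} applies.
\end{proof}

\subsection{The sphere with four marked points}

\begin{prop}\label{p:four}
Let $\Sigma=S^2$, and let $\bx$ have two points on each side of $L$. There are a pure mapping class $f$ and $c>0$ with $\nu(f^n)\ge cn$.
\end{prop}

\begin{proof}
The action on slopes of curves gives a surjection $\Gamma\to PSL_2(\Z)$ under which $\Gamma_L$ maps into a cyclic parabolic subgroup \cite[\S2.2.5]{FM}. The homogeneous quasimorphisms of the non-elementary hyperbolic group $PSL_2(\Z)$ form an infinite-dimensional space \cite{EF}. Vanishing on a cyclic subgroup is one linear condition. So there is a non-zero $q$ on $\Gamma$ as in Lemma \ref{l:q}. Take for $f$ a pure power of an element on which $q$ does not vanish.
\end{proof}

\section{Floer theory on symmetric products}\label{s:floer}

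\subsection{Links adapted to a curve}\label{s:link}
Let $L$ cut a closed symplectic surface $\Sigma$ of genus $g$ into parts $\Sigma_\pm$, of genera $g_\pm\ge0$ and areas $a_\pm$. Choose an integer $N\ge5$ such that $Na_+\notin\Z$ and
$$m_\pm:=\lfloor Na_\pm\rfloor-g_\pm\ge1 .$$
There are arbitrarily large such $N$. Put $k=m_++m_-+2g=N-1+g$.

Fix a complex structure on $\Sigma$. Let $X=\Sym^k\Sigma$, with its complex structure $J_X$, and let $\Delta\subset X$ be the diagonal divisor. The product form on $\Sigma^k$ induces a K\"ahler form $\omega_Y$ on $Y=X\setminus\Delta$. For every neighborhood $U$ of $\Delta$ there is a K\"ahler form $\omega_U$ on $X$ that equals $\omega_Y$ outside $U$ and whose cohomology class is independent of $U$ \cite[\S7]{Pe}. For $\eta>0$ put
$$\lambda=\frac{1+2\eta(k+g-1)}{N}.$$
We fix $\eta$ so small that $[\omega_U]+\eta[\Delta]$ is a K\"ahler class, that $2\eta<\lambda<2/N$, and that $\lfloor Na_\pm\rfloor\lambda<a_\pm$.

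In the interior of $\Sigma_\pm$ choose $m_\pm$ disks of area $\lambda$ and $g_\pm$ annuli of area $\lambda-2\eta$. They are to be pairwise disjoint, and the cores of the annuli homologically independent. The closure $P$ of the complement of all these pieces is a connected planar surface. It contains $L$, it has $k$ boundary circles, and its area is $\lambda-2\eta(k-1)$. Therefore each of the $N$ components $B$ of $\Sigma\setminus\partial P$ satisfies
\begin{equation}\label{eq:mon}
\mathrm{area}(B)+2\eta(n_B-1)=\lambda,
\end{equation}
where $n_B$ is the number of boundary circles of $B$. In the terminology of \cite{CGHMS}, $\partial P$ is an $\eta$-monotone link.

Let $T\subset Y$ be the torus of configurations with one point on each circle of $\partial P$. Fix $\bx\in T$ and let $\nu$ be the function of \S\ref{s:nu} for $(\Sigma,\bx,L)$. The aim of this section is the following estimate.

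\begin{thm}\label{t:est}
If $\phi\in\Ham(\Sigma)$ is the identity near $\partial P$, then
$$e(L,\phi(L))\ge\frac{\eta}{k}\,\nu([\phi]).$$
\end{thm}

\subsection{Inflating the diagonal}
Let $U$ be an open neighborhood of $\Delta$ whose closure misses $T$. We use the following computation.

\begin{prop}[{\cite[\S\S4--5]{CGHMS}}]\label{p:disks}
The image of $\pi_2(X,T)$ in $H_2(X,T)$ has a basis $\{u_B\}$, indexed by the components of $\Sigma\setminus\partial P$. The class $u_B$ has Maslov index $2$, and
$$\omega_U(u_B)=\mathrm{area}(B),\qquad u_B\cdot\Delta=2(n_B-1),\qquad \partial u_B=[\partial B]$$
in $H_1(T)=H_1(\partial P)$. The count of holomorphic disks of Maslov index $2$ through a generic point of $T$ is $\pm1$ in each class $u_B$ and zero in all other classes.
\end{prop}

\begin{lem}\label{l:infl}
There is a K\"ahler form $\Omega$ on $X$ such that $\Omega-\omega_U$ has compact support in $U$ and
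\begin{equation}\label{eq:infl}
\int u^*\Omega=\int u^*\omega_U+\eta\;u\cdot\Delta
\end{equation}
for every map $u$ from a compact oriented surface that sends the boundary outside $U$.
\end{lem}

\begin{proof}
Let $\Theta$ be a K\"ahler form in the class $[\omega_U]+\eta[\Delta]$. By the $\partial\bar\partial$-lemma, $\mathcal O(\Delta)$ has a Hermitian metric with Chern form $(\Theta-\omega_U)/\eta$. Put $f=\eta\log|s_\Delta|^2$, where $s_\Delta$ is the canonical section, and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Poincar\'e--Lelong formula gives $\Theta+dd^cf=\omega_U+\eta[\Delta]$ as currents.

Choose $R$ with $\{f\le-R\}\subset U$. Let $\chi$ be a smooth convex function that is constant near $-\infty$ and equal to the identity on $[-R,\infty)$. Then $0\le\chi'\le1$, so
$$\Omega:=\Theta+dd^c\chi(f)=(1-\chi'(f))\,\Theta+\chi'(f)\,\omega_U+\chi''(f)\,\tfrac{i}{2\pi}\partial f\wedge\bar\partial f$$
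is a K\"ahler form. We have $\Omega-\omega_U=\eta[\Delta]+dd^c(\chi(f)-f)$, and $\chi(f)-f$ has compact support in $U$. This implies \eqref{eq:infl}.
\end{proof}

By \eqref{eq:mon} and \eqref{eq:infl}, $\Omega(u_B)=\lambda$ for all $B$. So $T\subset(X,\Omega)$ is monotone, with minimal Maslov number $2$. A monotone torus has non-zero quantum homology over $\Z_2$ as soon as the boundaries of the Maslov $2$ disks through a point add up to zero modulo $2$ \cite[\S6.1]{BC}. Since $\sum_B[\partial B]=0$, we obtain $QH(T;\Z_2)\ne0$.

\subsection{Two filtrations on the Floer complex}
We use monotone Lagrangian Floer theory over $\Z_2$ as in \cite{LZ}. All Hamiltonians $K$ on $X$ will vanish near $\overline U$, and all almost complex structures will equal $J_X$ there. This is compatible with transversality. Indeed, all Floer trajectories and disks meet $X\setminus\overline U$, and non-constant holomorphic spheres have Chern number at least $N$, so they do not bubble off in the moduli spaces concerned. Note that the chords of $K$ from $T$ to $T$ stay outside $\overline U$.

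For non-degenerate $K$, the complex $CF_*(K)$ is spanned by capped chords $\tilde x=(x,\bar x)$, with action
$$\mathcal A_K(\tilde x)=\int_0^1K_t(x(t))\,dt-\int\bar x^*\Omega .$$
It is finite-dimensional in each degree. The unit of $QH(T;\Z_2)$ determines a non-zero class $1_K\in HF_*(K)$, and these classes correspond under continuation maps. Given $K$, $K'$ and $\epsilon>0$, there are regular continuation data for which each trajectory $u$ from $\tilde x$ to $\tilde x'$ satisfies
\begin{equation}\label{eq:cont}
\mathcal A_{K'}(\tilde x')+E(u)\le\mathcal A_K(\tilde x)+\int_0^1\max(K'_t-K_t)\,dt+\epsilon ,
\end{equation}
where $E(u)$ is the energy.

Join the endpoints of a chord $x$ to $\bx$ by paths in $T$. This gives a loop in $Y$ and hence, by isotopy extension, an element of $\Gamma$. Loops in $T$ give elements of $\Gamma_L$, because $\partial P$ is disjoint from $L$. By \eqref{eq:nu}, the value of $\nu$ on our element is independent of the paths. We denote it by $\nu(x)$. A meridian of $\Delta$ gives a half twist, and a generic capping is transverse to $\Delta$. So $\nu(x)$ is finite for chords that admit a capping.

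\begin{lem}\label{l:energy}
A continuation trajectory $u$ from $x$ to $x'$ satisfies
$$\eta\,|\nu(x)-\nu(x')|\le E(u).$$
\end{lem}

\begin{proof}
The set $u^{-1}(\overline U)$ is compact and lies in the interior of the strip. Near it $u$ is $J_X$-holomorphic. By \eqref{eq:infl} and the positivity of $\omega_U$,
$$E(u)\ge\int_{u^{-1}(U)}u^*\Omega\ge\eta\;u\cdot\Delta .$$
The set $u^{-1}(\Delta)$ is finite. Near each of its points we can translate the holomorphic germ of $u$ by a small generic vector. It then meets $\Delta$ transversely and positively, at smooth points. So the boundary loop of $u$ is a product of $u\cdot\Delta$ conjugates of meridians in $\pi_1(Y)$. This loop consists of $x$, $x'$ and two paths in $T$. By \eqref{eq:nu}, $|\nu(x)-\nu(x')|\le u\cdot\Delta$.
\end{proof}

Define
$$c(K)=\min_{[z]=1_K}\ \max_{\tilde x\in z}\ \mathcal A_K(\tilde x),\qquad
c_\nu(K)=\min_{[z]=1_K}\ \max_{\tilde x\in z}\ \bigl(\mathcal A_K(\tilde x)+\eta\,\nu(x)\bigr).$$
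The first is the usual spectral invariant. Adding the inequality of Lemma \ref{l:energy} to \eqref{eq:cont} gives
\begin{equation}\label{eq:monot}
c_\nu(K')\le c_\nu(K)+\int_0^1\max(K'_t-K_t)\,dt ,
\end{equation}
and $c$ satisfies the same inequality. So both functions extend continuously to degenerate Hamiltonians, and both are non-decreasing in $K$. Moreover,
\begin{equation}\label{eq:comp}
\text{if $\nu(x)=n$ for all chords $x$ of $K$, then } c_\nu(K)=c(K)+\eta n .
\end{equation}
This is clear for non-degenerate $K$. In general, each chord of a $C^2$-small perturbation of $K$ is close to a chord of $K$ and has the same value of $\nu$. Finally, $c(K)$ is always the action of a capped chord of $K$ \cite{LZ}.

\subsection{Proof of Theorem \ref{t:est}}
Let $G^-\le0\le G^+$ be as in \eqref{eq:e}, with time-one map $\psi$ and $\psi(L)=\phi(L)$. Then $\sigma=\psi^{-1}\phi$ preserves $L$. Choose a Hamiltonian $H$ whose flow $\sigma_t$ ends at $\sigma$, and put
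$$H^\pm_t=H_t+G^\pm_t\circ\sigma\circ\sigma_t^{-1}.$$
Then $H^-\le H\le H^+$. If $\psi^\pm_t$ is the flow of $G^\pm$, the flow of $H^\pm$ is $\sigma_t\sigma^{-1}\psi_t^\pm\sigma$. So $H^-$ and $H^+$ are joined by a smooth family $H^\tau$, $\tau\in[0,1]$, of Hamiltonians with flows $\phi^\tau_t$ and time-one map $\phi$.

Under the isotopies $\sigma_t$ and $\phi_t^\tau$ the torus $T$ sweeps out a compact subset of $Y$. Choose $U$ with closure disjoint from this set. Choose also a function $\rho:X\to[0,1]$ equal to $1$ near this set and to $0$ near $\overline U$. To a Hamiltonian $F$ on $\Sigma$ we associate the Hamiltonian $\rho\cdot\sum_iF_t(x_i)$ on $X$, and we write $c(F)$ and $c_\nu(F)$ for its invariants. For $F=H$ and $F=H^\tau$ the cut-off does not affect the chords.

The mapping class of a chord of $H$ has the form $[f_1\sigma f_0]$, where $f_0$ and $f_1$ slide points along $\partial P$ and are supported away from $L$. So $\nu=0$ on these chords. The chords of $H^\tau$ are the paths $\phi_t^\tau(x)$, $x\in T$, and on all of them $\nu$ equals $\nu([\phi])$. From \eqref{eq:monot} and \eqref{eq:comp} we get
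\begin{equation}\label{eq:chain}
c(H^-)+\eta\,\nu([\phi])=c_\nu(H^-)\le c_\nu(H)=c(H)\le c(H^+).
\end{equation}

It remains to compute $c(H^+)-c(H^-)$. The chords of $H^\tau$ form a connected manifold, so their actions fill a single coset of $\lambda\Z$. The function
$$\Sigma\ni z\longmapsto\int_0^1(\partial_\tau H^\tau_t)(\phi^\tau_t(z))\,dt$$
generates the vector field $(d\phi_1^\tau)^{-1}\partial_\tau\phi_1^\tau=0$. It is therefore constant, equal to its mean $\int_0^1\int_\Sigma\partial_\tau H_t^\tau\,\omega\,dt$. The $\tau$-derivative of the action of a chord is a sum of $k$ values of this function. Since $c(H^\tau)$ is continuous in $\tau$ and is an action value,
$$c(H^+)-c(H^-)=k\int_0^1\!\!\int_\Sigma(G_t^+-G_t^-)\,\omega\,dt .$$
Together with \eqref{eq:chain} this proves the theorem. \qed

\section{Proof of the main geometric statements}\label{s:main}

\subsection{Proof of Theorem \ref{t:A}}\label{s:A}

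We start with a construction that works in every dimension. An exact Lagrangian isotopy $L_t$, $t\in[0,1]$, is generated by functions $G_t:L_t\to\R$. Its length is $\int_0^1(\max G_t-\min G_t)\,dt$.

\begin{lem}\label{l:cover}
Let $\pr:\widetilde M\to M$ be an infinite cyclic cover of a closed symplectic manifold. Let $y:\widetilde M\to\R$ be a smooth function that increases by $1$ under a generator of the deck group. Let $L_t\subset\{0\le y\le1\}$ be an exact isotopy of closed connected Lagrangians, of length less than $\ell$, and assume that $y=0$ near $L_0\cup L_1$. Then $\pr(L_0)$ and $\pr(L_1)$ are the ends of an embedded Lagrangian cobordism $V\cong\R\times L_0$ with $\mathcal S(V)\le2\ell$.
\end{lem}

\begin{proof}
After reparametrizing and adding functions of $t$, we may assume that $0\le G_t<\ell$. The Hamiltonian flow $R_t$ of $y$ covers a flow on $M$, so it is complete. It preserves $y$ and fixes $L_0$ and $L_1$. The isotopy $L'_t=R_{\ell t}(L_t)$ still joins $L_0$ to $L_1$, and it is generated by
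$$K_t=\ell y+G_t\circ R_{\ell t}^{-1},\qquad 0\le K_t<2\ell .$$
If two distinct points of $L'_t$ have the same image in $M$, their values of $y$ differ by $1$. Hence their values of $K_t$ are different.

Choose a smooth non-decreasing $\beta:\R\to[0,1]$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, with $\beta'>0$ wherever $0<\beta<1$. The set
$$V=\bigl\{\bigl(s,\ \beta'(s)K_{\beta(s)}(x),\ \pr(x)\bigr)\ \big|\ s\in\R,\ x\in L'_{\beta(s)}\bigr\}$$
is the projection of a Lagrangian suspension, so it is an immersed Lagrangian. Where $\beta'>0$ it has no double points, by the previous paragraph. Where $\beta'=0$ it has none either, since $\pr$ is injective on $\{y=0\}$. Its planar projection lies in the region $0\le h\le2\ell\beta'(s)$, whose area is $2\ell$.
\end{proof}

Now let $L\subset\Sigma$ be as in Theorem \ref{t:A}. Then $g_\pm\ge1$, and we may assume $a_+\ge a_-$. Choose a link as in \S\ref{s:link}, with $N$ large; in particular $m_-\ge2g$. The side $\Sigma_\pm$ contains $k_\pm=\lfloor Na_\pm\rfloor+g_\pm$ points of $\bx$.

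Take all $m_+$ disks in $\Sigma_+$ and $2g$ of the disks in $\Sigma_-$. Join them into a tree by arcs in $P$ that cross $L$ once in total, and thicken slightly. The result is a disk $Z$ that misses the remaining disks and the annuli, and that meets $L$ in one arc. It contains
$$j=\lfloor Na_+\rfloor-g_++2g>\lfloor Na_+\rfloor+g\ge\max\{k_+,k_-\}$$
points of $\bx$. Since $\mathrm{area}(P)<\lambda$, the half-disk $Z\cap\Sigma_-$ has area less than $b:=(2g+1)\lambda$.

Let $\phi$ be an area preserving Dehn twist supported in a thin collar of $\partial Z$ inside $Z$. It is Hamiltonian, being supported in a disk, and it is the identity near $\partial P$. Theorem \ref{t:est} and Proposition \ref{p:twist} give
$$d_H(L,\phi^n(L))\ge e(L,\phi^n(L))\ge\frac\eta k\,\nu(t_Z^n)\ge cn .$$

We turn to the shadow. Inside one of the annuli chosen in $\Sigma_+$, take a thin annulus $O$ with the same core. Choose a map $\Sigma\to\R/\Z$ that vanishes outside $O$ and winds once, monotonically, across $O$. It defines an infinite cyclic cover $\widetilde\Sigma$ and a function $y$ as in Lemma \ref{l:cover}. Let $\widetilde L$ and $\widetilde Z$ be the lifts of $L$ and $Z$ to $\{y=0\}$.

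On the negative side of $\widetilde L$ choose a half-disk $D_-$ of area less than $b$, attached to $\widetilde L$ along an arc, which is a relative neighborhood of the part of $\widetilde Z$ on that side. On the positive side choose a half-disk $D_+\subset\{0\le y\le1\}$ of the same area, attached along a disjoint arc and missing $\widetilde Z$. To obtain it, run a thin band from $\widetilde L$ across the lift of $O$, avoiding $\widetilde Z$, and end it with a disk in $\{y=1\}$. This is possible because $\Sigma_+\setminus(Z\cup O)$ is connected, and because $\{y=1\}$ is a whole copy of $\Sigma\setminus O$, which has area greater than $b$ for large $N$.

Push the first arc across $D_-$ and the second across $D_+$, sweeping out area at equal rates. This is an exact isotopy $\Lambda_t$ with $\Lambda_0=\widetilde L$ and $\Lambda_1\cap\widetilde Z=\emptyset$. Its generating function is monotone on each of the two moving arcs and locally constant elsewhere. So its length is $\mathrm{area}(D_-)<b$.

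Let $\tilde\phi$ be the diffeomorphism of $\widetilde\Sigma$ that lifts $\phi$ on $\widetilde Z$ and is the identity elsewhere. It preserves $y$ and fixes $\Lambda_1$. The concatenation of $\Lambda_t$ and $\tilde\phi^n(\Lambda_{1-t})$ joins $\widetilde L$ to $\tilde\phi^n(\widetilde L)$ and has length less than $2b$. Lemma \ref{l:cover} gives an embedded Lagrangian cylinder $V$ with ends $L$ and $\phi^n(L)$ and
$$\mathcal S(V)\le4b\le 8(2g+1)/N .$$
It is weakly exact, since $\pi_2(\R^2\times\Sigma,V)\cong\pi_2(\Sigma,L)=0$. Taking $N$ large completes the proof. \qed

\begin{rem}
a. The construction can be made to avoid one given point on each side of $L$. On the complement of these two points, $\omega$ has a primitive for which $L$ and the cylinders $V$ are exact. Removing points does not decrease $d_H$. So the conclusion of Theorem \ref{t:A} holds also for exact cobordisms in the twice punctured surface.

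b. The proof shows that $e(L,\phi^n(L))\to\infty$. Thus Theorem \ref{t:B} fails in every genus $g\ge2$.
\end{rem}

\subsection{Proof of Theorem \ref{t:B}}\label{s:B}

\begin{lem}\label{l:cyl}
Let $V\subset\R^2\times S^2$ be a connected monotone cobordism with at least one end, all of whose ends are equators. Then $V$ is a cylinder.
\end{lem}

\begin{proof}
A hemisphere at an end has Maslov index $2$, and no disk has Maslov index $1$. So all Maslov indices are even. Every loop in $V$ bounds a disk in $\R^2\times S^2$, hence $V$ is orientable.

Let $V'$ be a small push-off of $V$ along the differential of a Morse function that equals $|s|$ on the ends. Its ends are shifted vertically, and $V\cdot V'=\pm\chi(V)$. Let $W$ be the locally finite cycle formed by distant parts of the ends of $V$, capped with hemispheres. Then $W$ misses $V'$. The compact cycle $V-W$ is homologous to a multiple of a sphere $\{pt\}\times S^2$ that also misses $V'$. So $\chi(V)=0$.
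\end{proof}

Conversely, a Lagrangian cylinder $V$ between equators is monotone, because $H_2(\R^2\times S^2,V)$ is generated by the two hemispheres at one end. In particular,
\begin{equation}\label{eq:half}
\text{every class in $H_2(\R^2\times S^2,V)$ has area in $\tfrac12\Z$.}
\end{equation}

\subsubsection{The inequality $e\le d$}
Both $d$ and $e$ are symmetric. Let $V$ be a monotone cobordism with left end $L$ and right end $L'$, and let $A>\mathcal S(V)$. By Lemma \ref{l:cyl}, after discarding closed components, $V$ is a cylinder. Surround the projection of its non-cylindrical part by a disk of area less than $A$ whose boundary crosses each of the two rays once. After an area preserving change of coordinates in the plane, we may then assume the following. Outside a compact subset of $\mathrm{Int}(Q)\times S^2$, where $Q=[0,1]\times[-A/2,A/2]$, the cobordism is a product over the axis $\{h=0\}$.

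Choose a Weinstein neighborhood of $V$, over a slightly longer interval,
$$\mathcal N=\{(a,b,\theta,p)\mid a\in[-1,2],\ \theta\in\R/\Z,\ |b|<r,\ |p|<r\},\qquad r<\tfrac12 .$$
Here the symplectic form is $da\wedge db+d\theta\wedge dp$, and $V$ is $\{b=p=0\}$. For $a$ outside a compact subset of $(0,1)$ we take the coordinates to be of product type: $(a,b)=(s,h)$, and $(\theta,p)$ are coordinates near $L$ or $L'$. For small $r$ we have $\mathcal N\cap(Q\times S^2)=\{0\le a\le1\}$, and $\mathcal N$ stays away from the top and bottom sides of $Q$.

Given $\delta>0$, introduce on $\mathcal N$ the complex coordinates
$$z=\xi+iv=\delta a+ib/\delta,\qquad w=\theta+ip .$$
The symplectic form is the flat K\"ahler form $d\xi\wedge dv+d\theta\wedge dp$. Embed a large rectangle of the plane in a sphere $S_0$ of integer area. Choose a compatible almost complex structure $J$ on $S_0\times S^2$ that is given by $(z,w)$ on $\mathcal N$, and for which the spheres $\{pt\}\times S^2$ are holomorphic over a neighborhood of $S_0\setminus\mathrm{Int}(Q)$.

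The class $[\{pt\}\times S^2]$ has minimal positive area. By Gromov's theorem \cite{Gr}, \cite[\S9.4]{MS}, the $J$-holomorphic spheres in this class are the fibers of a smooth fibration $\Pi$ of $S_0\times S^2$ over a sphere. We call \emph{leaves} the fibers that meet $Q\times S^2$. They are contained in $Q\times S^2$. So the intersection of a leaf $C$ with $\mathcal N$ lies in $\{0\le\xi\le\delta\}$. It is a closed complex curve, of area at most $1$, in the open set $\{|v|<r/\delta,\ |p|<r\}\subset\C\times\C/\Z$. A \emph{sheet} of $C$ is a connected component of $C\cap\mathcal N\cap\{|p|<r/2\}$.

\begin{lem}\label{l:graph}
If $\delta$ is small enough, each leaf has at most one sheet that meets $\{|v|\le1\}$. Such a sheet is the graph $z=f(w)$ of a holomorphic function on the annulus $\{|p|<r/2\}$.
\end{lem}

\begin{proof}
Put $\kappa=2/r$ and assume $r/\delta>2\kappa+3$. Call a sheet \emph{central} if it contains a point $x$ with $|v(x)|\le\kappa+2$.

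\emph{Step 1.} On such a sheet $E$ we have $|v-v(x)|<\kappa$. Otherwise, $E$ being connected, there would be more than $2/r^2$ disjoint balls of radius $r/2$ centered on $E$. By the Lelong inequality the leaf has area at least $\pi r^2/4$ in each of them, and the total exceeds $1$. It follows that $w:E\to\{|p|<r/2\}$ is proper. It is therefore a branched covering, and its degree is at most $1/r$.

\emph{Step 2.} We show that a leaf $C$ has at most one central sheet. By the coarea formula, $p|_{C\cap\mathcal N}$ has a regular value $p_0$ with $|p_0|<\sqrt\delta$ whose level set has length at most $1/\sqrt\delta$. Each central sheet $E$ meets this level in a non-empty union of circles. Each component of $E\setminus\{p=p_0\}$ covers one of the two halves of the annulus, so it has area at least $r/4$ when $\delta$ is small.

Let $\alpha$ be one of these circles. The symplectic form on $\mathcal N$ has the primitive $-(v\,d\xi+p\,d\theta)$, which vanishes on $V$, and
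$$\Bigl|\oint_\alpha v\,d\xi+p\,d\theta\Bigr|\le\Bigl|\oint_\alpha\xi\,dv\Bigr|+\frac{|p_0|}{r}\le\sqrt\delta\Bigl(1+\frac1r\Bigr).$$
Join $\alpha$ to $V$ by a cylinder in $\mathcal N$ and apply \eqref{eq:half}. Each of the two disks bounded by $\alpha$ in $C$ then has area within $O(\sqrt\delta)$ of $\frac12\Z$. Both areas are at least $r/4$ and their sum is $1$. So both equal $\frac12+O(\sqrt\delta)$.

Two distinct such circles would thus bound an annulus in $C$ of area $O(\sqrt\delta)$. But this annulus contains a component of some $E\setminus\{p=p_0\}$, of area at least $r/4$. This is impossible for small $\delta$, since the implied constants depend only on $r$.

\emph{Step 3.} Let $x$ vary in the connected set $\{0\le a\le1,\ |v|\le1,\ |p|<r/2\}$, and let $C_x$ be the leaf through $x$. Its only central sheet is the one containing $x$, and this sheet lies in $\{|v|<\kappa+1\}$. So $C_x$ misses the boundary of the rectangle $\{w=0,\ |v|\le\kappa+2\}\subset\mathcal N$, and its intersection number with the rectangle is the degree of the sheet. This number is independent of $x$. It equals $1$ when $a(x)=0$, because $C_x$ is then a product fiber. Hence the degree is always $1$.
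\end{proof}

We continue with the proof of $e\le d$. By Lemma \ref{l:graph}, the map $a\mapsto\Pi(a,0,0,0)$, $a\in[0,1]$, is an embedded arc. So we can identify the space of leaves with $Q$ in such a way that $\Pi$ is the first projection near $\partial Q\times S^2$ and this arc is the axis $[0,1]\times\{0\}$. The leaf over $(s,0)$ contains a graph $z=f_s(w)$ with $f_s(0)\in\R$ and $0\le\mathrm{Re}f_s\le\delta$. The gradient estimate for harmonic functions gives $f_s'=O(\delta)$ on the circle $\{p=0\}$. Therefore
\begin{equation}\label{eq:close}
\mathrm{Im}f_s=O(\delta)\quad\text{on }\{p=0\}.
\end{equation}

Next we modify the symplectic form. Fix a smooth convex non-decreasing function $\chi$, independent of $\delta$, that is constant near $0$ and satisfies $\chi(t)=t$ for $t\ge r^2/32$. On $\mathcal N$ put
$$\Phi(v,p)=\frac{p^2}{4}+\chi\Bigl(\frac{v^2}{2}+\frac{p^2}{4}\Bigr),\qquad
\tilde\omega=d\xi\wedge d(\partial_v\Phi)+d\theta\wedge d(\partial_p\Phi).$$
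This agrees with the symplectic form when $(v,p)$ is outside a compact subset of $\{|v|<1,\ |p|<r/2\}$. So it extends to a closed form on $Q\times S^2$. It has the following properties.

\begin{enumerate}
\item \emph{$\tilde\omega$ is positive on all leaves, and $\tilde\omega^2\ge0$.} Indeed, $\Phi-p^2/4$ is convex, so $\tilde\omega\ge\frac12d\theta\wedge dp$ as $(1,1)$-forms on $\mathcal N$. In the modified region the leaves are graphs over the $w$-annulus.

\item \emph{$\frac12\int_{Q\times S^2}\tilde\omega^2=A$.} On $\mathcal N$ the volume density is the Hessian determinant of $\Phi$. Its integral is not affected by a compactly supported change of $\Phi$.

\item \emph{Parallel transport along a vertical side of $Q$ preserves the equator $\{p=0\}$, and the transport along the upper half of the side retraces that along the lower half.} Here transport refers to the $\tilde\omega$-orthogonal complement of the leaves. Over a vertical side $d\xi=0$, so transport preserves $\theta$ and $\partial_p\Phi$. The statement follows since $\Phi$ is even in $p$ and in $v$.

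\item \emph{Parallel transport along the axis takes $L$ to $L'$.} By \eqref{eq:close}, for small $\delta$ we have $\tilde\omega=\frac12d\theta\wedge dp$ near the circles $\{z=f_s(w),\ p=0\}$. The horizontal distribution there is $\ker dw$. So the curves $s\mapsto(f_s(w),w)$ with $w\in\R/\Z$ are horizontal.
\end{enumerate}

Trivialize $\Pi$ over $Q$ by parallel transport along vertical segments, starting from the bottom side. In this trivialization $\tilde\omega=\omega+ds\wedge\beta$ for a one-form $\beta$. Since $d\tilde\omega=0$, the form $\beta$ is closed on each slice $\{s=\mathrm{const}\}$. Hence
$$\tilde\omega=\omega+ds\wedge dK,\qquad \tfrac12\tilde\omega^2=\partial_hK\;ds\wedge dh\wedge\omega ,$$
for a function $K(s,h,x)$ that vanishes over the bottom side. Put $G_s^+=K(s,0,\cdot)$. By (1), $G^+\ge0$, and its integral is the volume over the lower half of $Q$. Its flow $\psi_s^+$ is the parallel transport along the axis. So $\psi^+_1(L)=L'$, by (3) and (4).

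Starting from the top side instead, we obtain $G^-\le0$, whose integral is minus the volume over the upper half. Its flow is $\psi_s^-=\ell_s\psi_s^+$, where $\ell_s$ is the transport from bottom to top. By (3), $\ell_0=\ell_1=\mathrm{id}$, and the loop $\ell_s$ is a clutching function for the $S^2$-bundle $\Pi$ on $S_0\times S^2$. The total space is spin, so this bundle is trivial. As $\Ham(S^2)\hookrightarrow\mathrm{Diff}^+(S^2)$ is a homotopy equivalence, the loop $\ell_s$ is contractible in $\Ham(S^2)$.

Thus the pair $G^\pm$ is admissible in \eqref{eq:e}, and (2) gives $e(L,L')\le A$.

\subsubsection{The inequality $d\le e$}\label{s:glue}
Let $G^\pm$ be admissible in \eqref{eq:e}, with flows $\psi_s^\pm$, and let $A$ be the integral of $G^+-G^-$. Reparametrize so that $G^\pm_s$ vanishes for $s$ near $0$ and $1$, and extend it by zero to all $s\in\R$. The maps
$$\Psi^\pm(s,h,x)=\bigl(s,\ h+G^\pm_s(\psi^\pm_s(x)),\ \psi^\pm_s(x)\bigr)$$
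are symplectomorphisms of $\R^2\times S^2$. Glue the region $\{h\le G^+_s(x)\}$ to the region $\{h\ge G^-_s(x)\}$ along their boundaries, using $\Psi^-\circ(\Psi^+)^{-1}$. This map is the identity for $s\notin(0,1)$. The result is a symplectic manifold obtained from $\R^2\times S^2$ by inserting a piece of volume $A$ over the segment $[0,1]\times\{0\}$. It contains the Lagrangian cylinder $V=\Psi^+(\R\times\{0\}\times L)$, whose ends are $L$ and $L'$.

Identify a thin neighborhood of the segment with a subset of a sphere of area $\epsilon$, and prolong the two ends of $V$ over disjoint arcs towards a point $\infty$ of this sphere. The same insertion now yields a closed symplectic manifold $W$ of volume $A+\epsilon$. It is an $S^2$-bundle over a sphere, with clutching loop $\psi_s^-(\psi_s^+)^{-1}$. This loop is contractible, so $W$ is diffeomorphic to $S^2\times S^2$. It contains the symplectic sphere $F=\{\infty\}\times S^2$, of area $1$ and square zero.

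By the classification of ruled symplectic surfaces \cite{LM2,AM}, such a pair $(W,F)$ is symplectomorphic to $(S_1\times S^2,\{\infty\}\times S^2)$ with a product form. The sphere $S_1$ must have area $A+\epsilon$. We may assume that the symplectomorphism is the identity on $F$. Its normal derivative is then a map $S^2\to Sp(2,\R)$, which is null-homotopic. So, after a Hamiltonian isotopy, it matches the product neighborhoods of the two fibers.

Remove a small disk around $\infty$ from $S_1$, embed the rest in the plane, and extend the two ends of $V$ to horizontal rays. We obtain a Lagrangian cylinder between $L$ and $L'$ with shadow less than $A+\epsilon$. This completes the proof of Theorem \ref{t:B}. \qed

\subsection{Proof of Theorem \ref{t:C}}\label{s:C}
Apply \S\ref{s:link} to the equator $L$, with $N=5$. The link bounds four disks, two in each hemisphere. Let $f$ be the pure mapping class given by Proposition \ref{p:four}. It is a product of Dehn twists along curves in $P$. So it is represented by an area preserving diffeomorphism $\phi$ equal to the identity near $\partial P$, and on $S^2$ such a map is Hamiltonian. Theorems \ref{t:B} and \ref{t:est} give
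$$d(L,\phi^n(L))=e(L,\phi^n(L))\ge\frac\eta4\,\nu(f^n)\ge cn .$$

Now let $V:\phi^n(L)\leadsto(F_1,\dots,L,\dots,F_m)$ be a monotone cobordism with $F_i\in\mathcal F$. By Lemma \ref{l:cyl}, the component $V_0$ containing the positive end is a cylinder. Its other end is some $F\in\mathcal F\cup\{L\}$. Hence
$$\mathcal S(V)\ge\mathcal S(V_0)\ge d(\phi^n(L),F)\ge cn-d(L,F).$$
Take for $C$ the maximum of $d(L,F)$ over $F\in\mathcal F\cup\{L\}$. It is finite because all equators are Hamiltonian isotopic. \qed

\begin{rem}
We do not know whether $d=d_H$ on equators. By Theorem \ref{t:B} this is now the purely dynamical question whether $e=d_H$. We also do not know an analogue of Theorem \ref{t:A} in higher dimensions. Lemma \ref{l:cover} holds there, but the lower bound of \S\ref{s:floer} uses that the diagonal of a surface has real codimension two.
\end{rem}

\end{document}
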